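\documentclass[reqno]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{exa}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}^3}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Div}{\operatorname{div}}

\title[Fourier-Galerkin limits are suitable]{The local energy inequality for Fourier-Galerkin limits of the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The partial regularity theory for the three-dimensional Navier-Stokes equations applies to suitable weak solutions, which satisfy a local energy inequality. It is a long-standing question whether the Galerkin method with the Fourier eigenfunctions of the Stokes operator produces such solutions. We prove that it does: on the torus every limit is suitable, for all data of finite energy and without added regularization. The result extends to truncation by any symmetric convex body without facets, to the Friedrichs approximation in the whole space, and to implicit Euler time stepping. For truncation by cubes, a counterexample shows that the underlying uniform estimate is false; in that case we prove suitability when the kinetic energy of the limit has no jumps.
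\end{abstract}

\maketitle

\parindent=0mm
\parskip=3mm

\section{Introduction}

Consider the incompressible Navier-Stokes equations
\begin{equation}\label{ns}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \Div u=0,\qquad u(0)=u_0
\end{equation}
on $(0,T)\times\T$, where $\T=(\R/2\pi\Z)^3$, $\nu>0$, and the data $u_0\in L^2(\T)$, $f\in L^2_tH^{-1}_x$ are divergence-free. A \emph{weak solution} is a distributional solution $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ that is weakly continuous from $[0,T]$ to $L^2$. Its pressure is the mean-zero solution of $-\Delta p=\Div\Div(u\otimes u)$ and lies in $L^{5/3}_{t,x}$.

A weak solution is called \emph{suitable} if
\begin{align}
\frac12\int|u|^2\phi\,dx\Big|_{t}+\nu\int_0^t\!\!\int|\nabla u|^2\phi
\leq{}&\frac12\int|u_0|^2\phi(0,\cdot)\,dx+\int_0^t\langle f,\phi u\rangle\label{lei}\\
&+\int_0^t\!\!\int\frac{|u|^2}{2}(\partial_t\phi+\nu\Delta\phi)+\Big(\frac{|u|^2}{2}+p\Big)u\cdot\nabla\phi\notag
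\end{align}
for all $t\in[0,T]$ and all nonnegative $\phi\in C^\infty([0,T]\times\T)$. This \emph{local energy inequality} is the basis of the partial regularity theorems of Scheffer \cite{Sch77} and Caffarelli, Kohn and Nirenberg \cite{CKN82}. It is also the counterpart of the entropy condition for conservation laws (see \cite{DR00}).

There are two classical constructions of weak solutions. Leray's mollification of the transport velocity \cite{Ler34} yields suitable ones. Hopf's Galerkin method \cite{Hop51}, usually carried out with eigenfunctions of the Stokes operator (see \cite{RRS16}), yields the global energy inequality. But $\phi u$ does not belong to the Galerkin space, so it cannot be used as a test function to derive \eqref{lei}. Whether Galerkin limits are nevertheless suitable is a question that goes back to \cite{CKN82}. On the torus the eigenfunctions are Fourier modes, so the question also concerns the spectral method used to simulate turbulence.

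Guermond \cite{Gue06,Gue07} gave a positive answer for finite elements and other spaces with a discrete commutator property. Spaces of trigonometric polynomials lack this property, and he left their case open. Suitability is known if the Fourier-Galerkin equations are modified, by hyperviscosity \cite{GP03} or by a Voigt term \cite{BS17} that vanishes slowly enough. For the unmodified method, Biryuk, Craig and Ibrahim \cite{BCI07} obtain a conditional result, whose hypothesis is not supplied by the energy estimate. To our knowledge no unconditional result was available. Theorem \ref{main} below provides one.

The statement is of Lax-Wendroff type \cite{LW60}: limits of a numerical scheme satisfy the entropy condition. We take from Elling's theorem for unstructured grids \cite{Ell07} the device of an auxiliary length $H$ between the mesh size $h$ and the size of the domain. One class of errors is small because the relevant quantities are almost constant over distances $H$; the other is small for geometric reasons when $h/H$ is small. Here $h$ is the shortest resolved wavelength. The theorem of \cite{Ell07} itself does not apply, since a spectral scheme has neither a bounded stencil nor a cell entropy inequality.

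Two cases are not settled. We do not treat the Stokes eigenfunctions of a domain with no-slip boundary, and for truncation by cubes our result is conditional.

The scheme and the theorem are stated in Section \ref{s:notation}, and the proof occupies Section \ref{s:proof}. Section \ref{s:cube} shows what fails for cubes and what remains true. Consequences and variants are collected in Section \ref{s:appl}.

\section{Notation and assumptions}\label{s:notation}

\subsection{Landau symbols and Fourier series}
The truncation parameter $N$ is a large real number. We write $A=O(B)$ if $|A|\leq CB$ for all large $N$. The constant $C$ may depend on $\nu$, $T$, the body $K$ below, the test function $\phi$, and an upper bound for $\|u_0\|_2+\|f\|_{L^2_tH^{-1}_x}$, but on nothing else. Small positive constants of the same kind are called $c$.

The torus has total measure $1$, and $\hat w(k)=\int we^{-ik\cdot x}dx$. The Leray projection $\PP$ has the symbol $P_\xi=I-\xi\otimes\xi/|\xi|^2$, with $P_0=I$.

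\subsection{Galerkin spaces}
Let $K=-K\subset\R^3$ be compact and convex with nonempty interior, and let $\rho$ be the norm with unit ball $K$. We say that $K$ \emph{has no facets} if no plane meets $\partial K$ in a set of positive area.

Let $X_s$ be the space of real divergence-free trigonometric polynomials with frequencies in $sK$. The Galerkin space $V_N$ may be any linear space with
\begin{equation}\label{space}
X_{N-1}\subset V_N\subset X_N,\qquad \Delta V_N\subset V_N.
\end{equation}
Let $\Pi=\Pi_N$ be the $L^2$-orthogonal projection onto $V_N$, extended complex-linearly. It commutes with $\Delta$, so it is a contraction on every $H^s$. By \eqref{space}, it agrees with $\PP$ on frequencies $\rho(k)\leq N-1$, preserves the space of fields with frequencies $N-1<\rho(k)\leq N$, and annihilates all higher frequencies.

\subsection{The scheme}
The approximation $u_N(t)\in V_N$ solves
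\begin{equation}\label{gal}
\partial_tu_N-\nu\Delta u_N+\Pi F=\Pi f,\qquad F:=u_N\cdot\nabla u_N,\qquad u_N(0)=\Pi u_0.
\end{equation}
The energy identity
\begin{equation}\label{energy}
\|u_N(t)\|_2^2+2\nu\int_0^t\|\nabla u_N\|_2^2=\|\Pi u_0\|_2^2+2\int_0^t\langle f,u_N\rangle
\end{equation}
and the inequality $\|F\|_1\leq\|u_N\|_2\|\nabla u_N\|_2$ give
\begin{equation}\label{bounds}
\|u_N\|_{L^\infty_tL^2_x}+\|\nabla u_N\|_{L^2_{t,x}}+\|F\|_{L^2_tL^1_x}=O(1).
\end{equation}
By the usual compactness argument (see \cite{RRS16}), every sequence $N\to\infty$ has a subsequence along which $u_N$ converges to a weak solution $u$ in the following senses:
\begin{equation}\label{conv}
\text{weakly in }L^2_tH^1_x,\qquad\text{strongly in }L^3_{t,x},\qquad\text{weakly in }L^2_x\text{ for every }t.
\end{equation}
Any such $u$ is called a \emph{Galerkin limit}.

\subsection{The energy defect}
Let $p_N$ be the mean-zero function with $\PP F=F+\nabla p_N$. Then
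\[
\partial_tu_N-\nu\Delta u_N+u_N\cdot\nabla u_N+\nabla p_N=\Pi f+(\PP-\Pi)F.
\]
Multiply by $\phi u_N$ and integrate by parts. This shows that $(u_N,p_N,\Pi u_0,\Pi f)$ satisfies \eqref{lei} \emph{with equality}, once $\int_0^tE_N$ is added to the right-hand side, where
\begin{equation}\label{defect}
E_N(t):=\int F\cdot(\PP-\Pi)(\phi u_N)\,dx.
\end{equation}

To measure the part of the data near the cutoff, let $\ell\in C_tL^2_x\cap L^2_tH^1_x$ solve $\partial_t\ell-\nu\Delta\ell=f$, $\ell(0)=u_0$, and set
\[
\epsilon_N^2:=\sum_{\rho(k)>3N/4}|k|^2\int_0^T|\hat\ell(k,t)|^2dt.
\]
For fixed data this is the tail of a convergent series, so $\epsilon_N\to0$.

\subsection{Result}

\begin{thm}\label{main}
If $K$ has no facets, then every Galerkin limit is a suitable weak solution of \eqref{ns}. More precisely, there are numbers $\delta_N\to0$, depending only on $K$ and $\nu$, such that
\begin{equation}\label{est}
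\int_0^T|E_N(t)|\,dt=O(\delta_N+\epsilon_N)
\end{equation}
for every $\phi\in C^\infty([0,T]\times\T)$. If $K$ is the Euclidean unit ball, then $\delta_N=O(N^{-1/4})$.
\end{thm}

\subsection{An example}
Take any orthonormal basis of eigenfunctions of the Stokes operator on $\T$, ordered by eigenvalue. Let $N^2$ be the $m$th eigenvalue. The span of the first $m$ eigenfunctions satisfies \eqref{space} with $K$ the unit ball, even if it contains only part of the last eigenspace. Thus Theorem \ref{main} covers the classical construction. (For data of mean zero it makes no difference whether the constant fields are included.)

Other admissible bodies are ellipsoids and the sets $\{\sum_i|\xi_i|^q\leq1\}$ with $1<q<\infty$.

\section{Proof of Theorem \ref{main}}\label{s:proof}

There are two steps. First, $E_N$ is controlled by the dissipation in a layer of bounded thickness below the cutoff. The energy estimate shows that this dissipation is $O(1)$, whereas we need $o(1)$.

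Second, we show that the dissipation produced by $F$ cannot concentrate in one layer. It is a quadratic form in $F$, and we compare the kernels of these forms for two layers a distance $M$ apart. For pairs of points closer than $H$, the kernels almost agree if $MH$ is small. For all other pairs, both kernels are small if $NH$ is large. Hence $M$ consecutive layers dissipate almost equally, and each gets a share of order $1/M$.

\subsection{Reduction to the outer layers}
In this subsection $K$ may have facets. Comparing lattice points with the unit cubes centered at them gives
\begin{equation}\label{count}
\#\{k\in\Z^3:|\rho(k)-N|\leq R\}=O\big(R(N+R)^2\big)\qquad(R\geq1).
\end{equation}
Extend $F$ by zero for $t>T$, and define
\[
v(t):=\int_0^te^{\nu(t-t')\Delta}\PP F(t')\,dt',\qquad D(k):=2\nu|k|^2\int_0^\infty|\hat v(k,t)|^2dt,
\]
\[
B_R:=\sum_{N-R<\rho(k)\leq N}D(k).
\]
Since $\Pi$ commutes with $\Delta$, we have $u_N=\Pi(\ell-v)$ on $[0,T]$. In particular $\hat v=\hat\ell-\hat u_N$ for $\rho(k)\leq N-1$ and $t\leq T$. Times $t>T$ contribute at most $|\hat v(k,T)|^2$ to $D(k)$. Therefore \eqref{bounds} implies
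\begin{equation}\label{total}
\sum_{\rho(k)\leq N-1}D(k)=O(1).
\end{equation}
The next lemma is in the spirit of the conditional result of \cite{BCI07}.

\begin{lemma}\label{reduction}
With $R$ running over the integers,
\[
\int_0^T|E_N|\,dt=O\Big(\epsilon_N+N^{-1}+\sum_{1\leq R\leq N/4}R^{-3}B_R^{1/2}\Big).
\]
\end{lemma}
\begin{proof}
By \eqref{bounds} and \eqref{defect}, it suffices to bound $(\PP-\Pi)(\phi u_N)$ in $L^2_tL^\infty_x$. Expand $\phi=\sum_j\hat\phi(j,t)e^{ij\cdot x}$. For fixed $j$ let $R=\lceil\rho(j)\rceil+1$, and let $w_R$ be the part of $u_N$ with frequencies $\rho(k)>N-R$. All frequencies of $e^{ij\cdot x}(u_N-w_R)$ lie in $(N-1)K$, so
\[
g_j:=(\PP-\Pi)(e^{ij\cdot x}u_N)=(\PP-\Pi)(e^{ij\cdot x}w_R).
\]
The operator $\PP-\Pi$ is an orthogonal projection, and the frequencies of $g_j$ satisfy $N-1<\rho(k)\leq N+R$. The Cauchy-Schwarz inequality and \eqref{count} give
\[
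\|g_j\|_\infty=O\big(R^{1/2}(N+R)\|w_R\|_2\big).
\]
If $R>N/4$, this is $O(R^{3/2})$.

If $R\leq N/4$, observe that $\Pi$ commutes with the projection onto the frequencies $N-R<\rho(k)\leq N$, and that $|k|\geq cN$ there. From $u_N=\Pi(\ell-v)$ we obtain
\[
N\|w_R\|_{L^2_{t,x}}=O(\epsilon_N+B_R^{1/2}).
\]
Finally, since $\phi$ is smooth, the sum of $\sup_t|\hat\phi(j,t)|$ over all $j$ with a given value of $R$ is $O(R^{-4})$. Summation over $R$ proves the lemma.
\end{proof}

\subsection{Dissipation as a quadratic form}
For $k\in\Z^3$ and $\xi\in\R^3\setminus\{0\}$ put
\begin{equation}\label{Dkxi}
D(k;\xi):=\int_0^T\!\!\int_0^Te^{-\nu|\xi|^2|t-t'|}\;\overline{\hat F(k,t)}\cdot P_\xi\hat F(k,t')\,dt\,dt'.
\end{equation}
With $a=\nu|\xi|^2$, expanding the square shows that
\[
D(k;\xi)=2a\int_0^\infty\Big|\int_0^te^{-a(t-t')}P_\xi\hat F(k,t')\,dt'\Big|^2dt.
\]
Hence $D(k;\xi)\geq0$, and $D(k;k)=D(k)$ for $k\neq0$.

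\begin{lemma}\label{freeze}
For all $k\in\Z^3$ and all $\xi,\xi'$ with $\rho(\xi),\rho(\xi')\in[N/2,2N]$,
\[
D(k;\xi)=O(N^{-2}),\qquad D(k;\xi)-D(k;\xi')=O(|\xi-\xi'|N^{-3}).
\]
\end{lemma}
\begin{proof}
By \eqref{bounds}, $\int|\hat F(k,t)|^2dt=O(1)$ uniformly in $k$. The kernel $t\mapsto e^{-a|t|}$ has integral $2/a$. It decreases in $a$, so the kernels for $a$ and $a'$ have $L^1$ distance $|2/a-2/a'|$. Also $P_\xi-P_{\xi'}=O(|\xi-\xi'|/N)$. Both claims now follow from Young's inequality.
\end{proof}

The first bound is essentially the spectral estimate of \cite{BC12}. It gives
\begin{equation}\label{trivial}
B_R=O(R)\qquad(1\leq R\leq N/4).
\end{equation}

Let $\sigma$ be the measure on $\partial K$ for which $d\xi=s^2\,ds\,d\sigma(\omega)$ in the coordinates $\xi=s\omega$. It has a bounded density with respect to surface measure.

Fix a Schwartz function $\psi\geq0$ on $\R^3$ such that $\psi\geq1$ on the unit ball and $\Psi(z):=\int\psi(\xi)e^{i\xi\cdot z}d\xi$ vanishes for $|z|\geq1$. For instance, take a large multiple of the squared Fourier transform of an even nonnegative bump function supported in $|z|<1/2$. A smoothed version of the dissipation in the layer $\rho(k)\approx s$ is
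\begin{equation}\label{Y}
Y(s):=N^2\int_{\partial K}\sum_{k\in\Z^3}\psi(k-s\omega)\,D(k;N\omega)\,d\sigma(\omega)\ \geq0.
\end{equation}

We write $Y$ in physical space, as in the $TT^*$ argument of restriction theory \cite{Tom75}. Poisson summation gives
\[
\sum_k\psi(k-\xi)e^{ik\cdot z}=\Psi(z)e^{i\xi\cdot z}\qquad(z\in[-\pi,\pi)^3).
\]
Insert \eqref{Dkxi} into \eqref{Y}, and let $z\in[-\pi,\pi)^3$ represent $x-x'$. Then
\begin{equation}\label{Ykernel}
Y(s)=N^2\iiiint\Psi(z)\,F(t,x)\cdot\tau\big(sz,N^2(t-t')\big)F(t',x')\,dx\,dx'\,dt\,dt',
\end{equation}
where
\[
\tau(y,\theta):=\int_{\partial K}e^{i\omega\cdot y}e^{-\nu|\omega|^2|\theta|}P_\omega\,d\sigma(\omega).
\]
Define
\[
\gamma_N(M):=\sup_{\substack{s,s'\geq N/2\\|s-s'|\leq M}}\ \int_\R\sup_{|z|\leq1}|\tau(sz,\theta)-\tau(s'z,\theta)|\,d\theta.
\]
In the difference of two expressions \eqref{Ykernel}, estimate the space integrals by $\|F(t)\|_1\|F(t')\|_1$ and use Young's inequality in time. The substitution $\theta=N^2(t-t')$ absorbs the factor $N^2$, so \eqref{bounds} yields
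\begin{equation}\label{slow}
Y(s)-Y(s')=O(\gamma_N(M))\qquad(s,s'\geq N/2,\ |s-s'|\leq M).
\end{equation}

\subsection{Geometric estimates}
The absence of facets enters only through the following lemma of Riemann-Lebesgue type. Decay results of this kind are classical; we include a proof because no smoothness of $K$ is assumed.

\begin{lemma}\label{decay}
If $K$ has no facets and $g$ is bounded and measurable on $\partial K$, then $\int_{\partial K}e^{i\omega\cdot y}g\,d\sigma\to0$ as $|y|\to\infty$.
\end{lemma}
\begin{proof}
After a partition of unity and a rotation, we may consider
\[
\int_{\R^2}g(\eta)e^{iy\cdot(\eta,b(\eta))}d\eta,
\]
where $b$ is concave and Lipschitz on an open disc, its graph lies in $\partial K$, and $g$ is bounded with compact support in the disc. It suffices to treat sequences $y_m$ with $\lambda_m:=|y_m|\to\infty$ and $y_m/\lambda_m\to(n',n_3)\in\R^2\times\R$.

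The vector $q(\eta):=n'+n_3\nabla b(\eta)$ is nonzero almost everywhere. This is clear if $n_3=0$. Otherwise the zeros of $q$ maximize the concave function $b(\eta)+n'\cdot\eta/n_3$. The graph of $b$ over the set of maximizers lies in a plane, so that set has measure zero.

Fix $L>0$. Let $e_m(\eta):=e^{iy_m\cdot(\eta,b(\eta))}$, and let $A_m$ denote averaging over centered squares of side $L/\lambda_m$. Since $A_mg\to g$ in $L^1$,
\[
\int ge_m=\int(A_mg)e_m+o(1)=\int g\,A_me_m+o(1).
\]
At every point where $b$ is differentiable,
\[
|A_me_m(\eta)|\to\Big|L^{-2}\int_{[-L/2,L/2]^2}e^{iq(\eta)\cdot\zeta}d\zeta\Big|\leq\min\Big\{1,\frac{3}{L|q(\eta)|}\Big\}.
\]
Apply dominated convergence, first as $m\to\infty$ and then as $L\to\infty$.
\end{proof}

\begin{lemma}\label{gamma}
If $K$ has no facets, then $\gamma_N(M)\to0$ as $N\to\infty$, for each fixed $M$. If $K$ is the unit ball, then $\gamma_N(M)=O(M/N)$.
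\end{lemma}
\begin{proof}
Both $\tau$ and $\nabla_y\tau$ are $O(e^{-c|\theta|})$. By Lemma \ref{decay} and dominated convergence,
\[
\beta(r):=\int_\R\sup_{|y|\geq r}|\tau(y,\theta)|\,d\theta\to0\qquad(r\to\infty).
\]
Fix $H\in(0,1)$. For $|z|\leq H$ we have $|sz-s'z|\leq MH$. For $|z|\geq H$ we have $|sz|,|s'z|\geq NH/2$. Hence
\[
\gamma_N(M)\leq O(MH)+2\beta(NH/2).
\]
Let $N\to\infty$ and then $H\to0$.

For the unit ball,
\[
\tau(y,\theta)=4\pi e^{-\nu|\theta|}(I+\nabla_y\otimes\nabla_y)\frac{\sin|y|}{|y|}.
\]
Thus $|y|\,|\nabla_y\tau|=O(e^{-\nu|\theta|})$, and $\partial_s\big(\tau(sz,\theta)\big)=O(s^{-1}e^{-\nu|\theta|})$ uniformly in $z$. Integrate in $s$ and $\theta$.
\end{proof}

\subsection{Completion of the proof}
Set
\[
\delta_N^2:=\inf_{2\leq M\leq N/8}\Big(\frac1M+\frac MN+\gamma_N(M)\Big).
\]
By Lemma \ref{gamma}, $\delta_N\to0$. For the ball, the choice $M=N^{1/2}$ gives $\delta_N=O(N^{-1/4})$. In every case $\delta_N\geq N^{-1/4}$.

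We first find a layer inside the truncation set that dissipates little.

\begin{lemma}\label{good}
For $2\leq M\leq N/8$ there is $s'\in[N-2M,N-M]$ with
\[
Y(s')=O\Big(\frac1M+\frac MN\Big).
\]
\end{lemma}
\begin{proof}
Write $\xi^*:=N\xi/\rho(\xi)$. The set $S:=\{\xi:N-2M\leq\rho(\xi)\leq N-M\}$ has volume $O(MN^2)$, and
\[
\int_{N-2M}^{N-M}Y(s)\,ds\leq2\int_S\sum_k\psi(k-\xi)D(k;\xi^*)\,d\xi.
\]
The terms with $\rho(k-\xi)>M/2$ have total weight $\sum\psi(k-\xi)=O(1/M)$, because $\psi$ is a Schwartz function. By the first bound of Lemma \ref{freeze}, they contribute $O(MN^2\cdot M^{-1}\cdot N^{-2})=O(1)$.

In the remaining terms, $N/2\leq\rho(k)\leq N-1$ and $k-\xi^*=O(M)$. The second bound of Lemma \ref{freeze} gives $D(k;\xi^*)\leq D(k)+O(MN^{-3})$. So these terms contribute at most
\[
2\|\psi\|_1\sum_{\rho(k)\leq N-1}D(k)+O(MN^2\cdot MN^{-3})=O(1+M^2/N),
\]
by \eqref{total}. Divide by the length $M$ of the interval.
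\end{proof}

Now we transfer this smallness to the cutoff.

\begin{lemma}\label{layer}
$B_R=O(R^2\delta_N^2)$ for $1\leq R\leq N/4$.
\end{lemma}
\begin{proof}
Let $r_0:=\max_{|\xi|\leq1}\rho(\xi)$ and $J:=[N-R-r_0,N+r_0]$. For large $N$ we have $J\subset[N/2,2N]$.

Suppose $N-R<\rho(k)\leq N$ and $|\xi-k|\leq1$. Then $\rho(\xi)\in J$, $\psi(k-\xi)\geq1$ and $k-\xi^*=O(R)$. By Lemma \ref{freeze},
\[
D(k)\leq\psi(k-\xi)D(k;\xi^*)+O(RN^{-3}).
\]
Average over $|\xi-k|\leq1$ and sum over these $k$. All terms in \eqref{Y} are nonnegative, so with \eqref{count} we get
\begin{equation}\label{BY}
B_R=O\Big(\int_JY(s)\,ds+\frac{R^2}{N}\Big).
\end{equation}

Let $2\leq M\leq N/8$, and take $s'$ from Lemma \ref{good}. Every $s\in J$ can be reached from $s'$ in $O(R)$ steps of length at most $M$, staying above $N/2$. By \eqref{slow},
\[
Y(s)=O\Big(\frac1M+\frac MN+R\gamma_N(M)\Big)\qquad(s\in J).
\]
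Insert this in \eqref{BY}, use $|J|=O(R)$, and take the infimum over $M$.
\end{proof}

\subsection{Conclusion}\label{s:limit}
Lemmas \ref{reduction} and \ref{layer} give \eqref{est}. For fixed data, therefore, $\int_0^T|E_N|\to0$.

Let $u_N\to u$ as in \eqref{conv}, and fix $t$ and $\phi\geq0$. By the Calder\'on-Zygmund inequality, $p_N\to p$ in $L^{3/2}_{t,x}$. Moreover $\Pi u_0\to u_0$ in $L^2$ and $\Pi f\to f$ in $L^2_tH^{-1}_x$. So every term on the right-hand side of \eqref{lei}, written for the approximations, converges to the corresponding term for $u$. The two terms on the left-hand side are lower semicontinuous under the weak convergences in \eqref{conv}. Since the approximations satisfy equality up to $\int_0^tE_N$, the limit satisfies \eqref{lei}. This proves Theorem \ref{main}. \qed

\section{A counterexample for cubic truncation}\label{s:cube}

In this section $K=[-1,1]^3$, $N$ is an integer and $V_N=X_N$. Lemma \ref{decay} fails in the directions normal to the facets. Estimate \eqref{est} fails as well: flows concentrated in thin tubes along these directions move a fixed amount of energy over a fixed distance in vanishing time.

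\begin{exa}[A tube of width $1/N$]
Let $W\neq0$ be a real divergence-free Schwartz field on $\R^2$ whose Fourier transform is supported in $[-\frac12,\frac12]^2$. Then $W\cdot\nabla W\neq0$, because $\int y\cdot(W\cdot\nabla W)\,dy=-\int|W|^2$. For $N=2m$ and $x'=(x_2,x_3)$, set
\[
U(x'):=N\sum_{j\in\Z^2}W\big(N(x'+2\pi j)\big),\qquad G:=(0,U\cdot\nabla U).
\]
The frequencies of $U$ lie in $[-m,m]^2$, and $\|U\|_2=O(1)$. Since $N^{-1}U(\cdot/N)\to W$ in $C^1_{\rm loc}$, we have $\|G\|_2^2\geq cN^4$. Take $f=0$ and
\[
u_0=\alpha(x_1)\,(0,U(x')),\quad\alpha=2\cos mx_1+2\cos(m+1)x_1,\quad\phi=2-2\cos x_1.
\]
These data are divergence-free and bounded in $L^2$, and $\epsilon_N=0$ for large $N$.

At $t=0$ we have $F=\alpha^2G$. The Fourier coefficients of $\alpha^2$ at $\pm N$ and $\pm(N+1)$ are $1$ and $2$, respectively. The operator $\PP-\Pi$ annihilates $\phi u_0$ and $\phi\Delta u_0$. Hence $E_N(0)=0$ and
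\[
E_N'(0)=-\int F\cdot(\PP-\Pi)(\phi\,\Pi F)
=4\operatorname{Re}\sum_{k'}\overline{P_{(N+1,k')}\hat G(k')}\cdot P_{(N,k')}\hat G(k').
\]
The first component of $\hat G(k')$ vanishes and $|k'|^2\leq2N^2$, so $|P_{(N,k')}\hat G(k')|^2\geq\frac13|\hat G(k')|^2$. The two projections differ by $O(1/N)$. Therefore $E_N'(0)\geq cN^4$.

To bound $E_N''$, use the norm $\|w\|_A:=\sum_k|\hat w(k)|$. We have $\|u_0\|_A=O(N)$ and $\frac{d}{dt}\|u_N\|_A\leq CN\|u_N\|_A^2$. Thus $\|u_N\|_A=O(N)$ for $t\leq cN^{-2}$. On this interval \eqref{gal} gives
\[
\|\partial_t^ju_N\|_A=O(N^{1+2j}),\qquad\|\partial_t^ju_N\|_2=O(N^{2j})\qquad(j=0,1,2).
\]
The trilinear form in \eqref{defect} is $O(N\|w_1\|_A\|w_2\|_2\|w_3\|_2)$ for $w_1,w_2,w_3\in V_N$. Hence $E_N''=O(N^6)$. For a sufficiently small fixed $\theta>0$,
\[
\int_0^{\theta N^{-2}}E_N\,dt\geq c\theta^2-C\theta^3>0
\]
uniformly in $N$. So \eqref{est} does not hold for any sequence $\delta_N\to0$.
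\end{exa}

The data in this example depend on $N$, so it does not exhibit an unsuitable limit for fixed data. We do not know whether one exists. If it does, its kinetic energy must jump:

\begin{prop}
Let $u$ be a Galerkin limit for the cubic truncation. If $t\mapsto\|u(t)\|_2$ agrees almost everywhere with a continuous function on $(0,T)$, then $u$ is suitable.
\end{prop}
\begin{proof}
Along a subsequence, the measures $\mu_N:=\|\nabla u_N\|_2^2\,dt$ converge weakly to a measure $\mu$ on $[0,T]$, and $u_N(t)\to u(t)$ in $L^2$ for almost every $t$. By \eqref{energy},
\[
2\nu\mu([0,t])=\|u_0\|_2^2-\|u(t)\|_2^2+2\int_0^t\langle f,u\rangle\qquad\text{for a.e. }t.
\]
So $\mu$ has no atom in $(0,T)$. It has none at $0$ either, because $\liminf_{t\downarrow0}\|u(t)\|_2\geq\|u_0\|_2$. Inequality \eqref{lei} at $t=T$ follows from the case $t<T$ by weak continuity. We may therefore decrease $T$ and assume that $\mu$ has no atoms.

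By Lemma \ref{reduction}, \eqref{trivial} and Section \ref{s:limit}, it suffices to show that $B_R\to0$ for fixed $R$. Fix $\lambda\in(0,1)$, and let $w$ be the part of $u_N$ with frequencies in $\lambda NK$. Split
\[
F=F_1+F_2,\qquad F_1:=w\cdot\nabla u_N,\qquad F_2:=(u_N-w)\cdot\nabla u_N.
\]
Since $B_R^{1/2}$ is a seminorm in $F$, the two parts can be estimated separately.

Let $x_i$ be any coordinate, and $x'$ the other two. Bernstein's inequality in $x'$ gives $\|w\|_{L^2_{x_i}L^\infty_{x'}}=O(\lambda N)$ once $\lambda N\geq1$. Hence, for each fixed $k_i$,
\[
\sum_{k'}|\hat F_1(k)|^2\leq\|F_1\|^2_{L^1_{x_i}L^2_{x'}}=O(\lambda^2N^2\|\nabla u_N\|_2^2).
\]
The layer defining $B_R$ is covered by $6R$ planes $k_i=\text{const}$. By \eqref{Dkxi} and Young's inequality, $F_1$ contributes $O(R\lambda^2)$.

Next, $\|F_2\|_1\leq(\lambda N)^{-1}\|\nabla u_N\|_2^2$. By \eqref{count} and \eqref{Dkxi}, $F_2$ contributes
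\[
O\Big(R\lambda^{-2}\iint e^{-cN^2|t-t'|}d\mu_N(t)\,d\mu_N(t')\Big).
\]
This tends to zero, because the diagonal is a null set for $\mu\otimes\mu$. Finally let $\lambda\to0$.
\end{proof}

\section{Applications}\label{s:appl}

In this section $K$ again has no facets.

\subsection{Partial regularity}
Call a point \emph{singular} if $u$ is essentially unbounded in every neighbourhood of it. By \cite[Theorem B]{CKN82}, the singular set of a suitable weak solution with divergence-free force $f\in L^q_{t,x}$, $q>5/2$, has one-dimensional parabolic Hausdorff measure zero. By Theorem \ref{main}, this conclusion holds for every Galerkin limit with such a force.

\subsection{Local convergence of gradients}
A spectral method couples all points of the domain, so a singularity might spoil convergence far away from it. In the energy dissipation norm this does not happen. Let $\phi$ vanish at $t=0$ and $t=T$. The argument of Section \ref{s:limit} shows that
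\[
\lim_{N\to\infty}\nu\int_0^T\!\!\int|\nabla(u_N-u)|^2\phi
\]
exists and equals the right-hand side of \eqref{lei} minus its left-hand side, at $t=T$. In other words, the energy defect of $u$ in the sense of \cite{DR00} is the weak limit of $\nu|\nabla(u_N-u)|^2$.

On any open set where $u$ is bounded, mollification of \eqref{ns} shows that the local energy balance holds with equality. Consequently $\nabla u_N\to\nabla u$ \emph{strongly} in $L^2_{\rm loc}$ on the complement of the singular set, including near times at which $u$ is singular elsewhere.

\subsection{The Friedrichs approximation}
On $\R^3$, weak solutions are often constructed from \eqref{gal} with the sharp cutoff $\Pi=\PP\,1_{NK}(-i\nabla)$ (see \cite{BCD11}). Theorem \ref{main} holds for this approximation too, with $\phi$ compactly supported in $x$.

In the proof, replace Fourier series by Fourier integrals and cardinalities by volumes. Formula \eqref{Ykernel} then holds with $z=x-x'$, up to a normalizing constant, directly from the definition of $\Psi$. All six lemmas are unchanged. In Section \ref{s:limit}, the convergence of $u_N$ is strong in $L^3_{\rm loc}$ and that of $p_N$ is weak in $L^{5/3}$, which suffices for every term of \eqref{lei}.

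\subsection{Time stepping}
Let $K$ be the unit ball and $f=0$. Consider the implicit Euler scheme
\[
\frac{u^m-u^{m-1}}{\Delta t}-\nu\Delta u^m+\Pi(u^m\cdot\nabla u^m)=0,\qquad u^m\in V_N,\quad u^0=\Pi u_0.
\]
Its piecewise constant interpolants satisfy \eqref{bounds}. As $N\to\infty$ and $\Delta t\to0$, subsequences converge in $L^3_{t,x}$ to weak solutions (see \cite[Chapter III]{Tem77}). We claim that every limit satisfies \eqref{lei}, with $t=T$, for all $\phi\geq0$ that vanish near $T$. No relation between $N$ and $\Delta t$ is needed. For finite elements, a corresponding result is proved in \cite{BFS19}.

Multiply the scheme by $\phi(m\Delta t,\cdot)u^m$, use $2(u^m-u^{m-1})\cdot u^m\geq|u^m|^2-|u^{m-1}|^2$, and sum by parts in $m$. All terms pass to the limit as before, provided that $\Delta t\sum_m|E_N^m|\to0$, where $E_N^m$ is \eqref{defect} at step $m$.

To prove this, repeat Section \ref{s:proof} with time integrals replaced by sums of weight $\Delta t$, and with $\ell,v$ defined by the implicit Euler scheme for the heat equation. Now $\epsilon_N$ is bounded by a multiple of the $L^2$ norm of the part of $u_0$ with $|k|>3N/4$, and \eqref{total} still holds. Summing a geometric series shows that the kernel $e^{-a|t-t'|}$ in \eqref{Dkxi} becomes
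\[
\frac{2}{2+a\Delta t}\,(1+a\Delta t)^{-|m-m'|}.
\]
This kernel is positive, decreases in $a$, and again has total mass $2/a$. So Lemma \ref{freeze} holds. In \eqref{Ykernel} we have $a=\nu N^2$ for every $\omega$, so the time kernel factors out of the integral over the sphere, and \eqref{slow} holds with the bound $O(M/N)$. The remaining steps are unchanged and give
\[
\Delta t\sum_m|E_N^m|=O(N^{-1/4}+\epsilon_N)
\]
uniformly in $\Delta t$.

\begin{thebibliography}{CKN82}

\bibitem[BC12]{BC12} A.~Biryuk and W.~Craig, \emph{Bounds on Kolmogorov spectra for the Navier-Stokes equations}, Phys. D \textbf{241} (2012).

\bibitem[BCD11]{BCD11} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem[BCI07]{BCI07} A.~Biryuk, W.~Craig and S.~Ibrahim, \emph{Construction of suitable weak solutions of the Navier-Stokes equations}, Contemp. Math. \textbf{429} (2007).

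\bibitem[BFS19]{BFS19} L.~C.~Berselli, S.~Fagioli and S.~Spirito, \emph{Suitable weak solutions of the Navier-Stokes equations constructed by a space-time numerical discretization}, J. Math. Pures Appl. \textbf{125} (2019).

\bibitem[BS17]{BS17} L.~C.~Berselli and S.~Spirito, \emph{Suitable weak solutions to the 3D Navier-Stokes equations are constructed with the Voigt approximation}, J. Differential Equations \textbf{262} (2017).

\bibitem[CKN82]{CKN82} L.~Caffarelli, R.~Kohn and L.~Nirenberg, \emph{Partial regularity of suitable weak solutions of the Navier-Stokes equations}, Comm. Pure Appl. Math. \textbf{35} (1982).

\bibitem[DR00]{DR00} J.~Duchon and R.~Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier-Stokes equations}, Nonlinearity \textbf{13} (2000).

\bibitem[Ell07]{Ell07} V.~Elling, \emph{A Lax-Wendroff type theorem for unstructured quasiuniform grids}, Math. Comp. \textbf{76} (2007).

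\bibitem[GP03]{GP03} J.-L.~Guermond and S.~Prudhomme, \emph{Mathematical analysis of a spectral hyperviscosity LES model for the simulation of turbulent flows}, M2AN Math. Model. Numer. Anal. \textbf{37} (2003).

\bibitem[Gue06]{Gue06} J.-L.~Guermond, \emph{Finite-element-based Faedo-Galerkin weak solutions to the Navier-Stokes equations in the three-dimensional torus are suitable}, J. Math. Pures Appl. \textbf{85} (2006).

\bibitem[Gue07]{Gue07} J.-L.~Guermond, \emph{Faedo-Galerkin weak solutions of the Navier-Stokes equations with Dirichlet boundary conditions are suitable}, J. Math. Pures Appl. \textbf{88} (2007).

\bibitem[Hop51]{Hop51} E.~Hopf, \emph{\"Uber die Anfangswertaufgabe f\"ur die hydrodynamischen Grundgleichungen}, Math. Nachr. \textbf{4} (1951).

\bibitem[Ler34]{Ler34} J.~Leray, \emph{Sur le mouvement d'un liquide visqueux emplissant l'espace}, Acta Math. \textbf{63} (1934).

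\bibitem[LW60]{LW60} P.~Lax and B.~Wendroff, \emph{Systems of conservation laws}, Comm. Pure Appl. Math. \textbf{13} (1960).

\bibitem[RRS16]{RRS16} J.~C.~Robinson, J.~L.~Rodrigo and W.~Sadowski, \emph{The three-dimensional Navier-Stokes equations}, Cambridge University Press, 2016.

\bibitem[Sch77]{Sch77} V.~Scheffer, \emph{Hausdorff measure and the Navier-Stokes equations}, Comm. Math. Phys. \textbf{55} (1977).

\bibitem[Tem77]{Tem77} R.~Temam, \emph{Navier-Stokes equations. Theory and numerical analysis}, North-Holland, 1977.

\bibitem[Tom75]{Tom75} P.~A.~Tomas, \emph{A restriction theorem for the Fourier transform}, Bull. Amer. Math. Soc. \textbf{81} (1975).

\end{thebibliography}

\end{document}
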